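\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\bar\beta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}
\newcommand{\rem}{\medskip\noindent{\bf Remark. }}

\title{Condensation in the Morse gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that classical particles in $\R^3$ interacting via the Morse potential $e^{2\varrho(1-r)}-2e^{\varrho(1-r)}$ undergo a first order phase transition at all low temperatures, for every $\varrho$ in an interval above the stability threshold $\ln 16$. We find the asymptotics of the density jump and of the condensation fugacity. As a consequence, the Brydges-Federbush bound on the convergence radius of the Mayer series has an asymptotically optimal exponent.
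\end{abstract}

\section{Introduction}

The Mayer series was introduced with two purposes: to compute the equation of state of a real gas from the forces between its molecules, and to explain why the gas condenses \cite{MM}. Only the first has a satisfactory mathematical theory. In 1963 Penrose \cite{Pe} and Ruelle \cite{Ru63} proved that the series converges at small fugacity for every stable and tempered pair potential. Their radius contains a factor $e^{-2\beta B}$, where $B$ is the stability constant. Brydges and Federbush \cite{BF} replaced it by $e^{-\beta B}$ for absolutely summable potentials. Morais, Procacci and Scoppola \cite{MPS}, who took the Morse potential as their test case, extended that method to Lennard-Jones type potentials, and Procacci and Yuhjtman \cite{PY} obtained the factor $e^{-\beta B}$ in full generality. These theorems describe a region where the system is certainly a gas. They do not say whether it ever stops being one.

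Phase transitions are notoriously hard to establish in the continuum. Lebowitz and Penrose \cite{LP} derived the van der Waals-Maxwell theory in the limit of an attraction of infinite range. Ruelle \cite{Ru71} treated the Widom-Rowlinson model, which has a symmetry between two species, and Johansson \cite{Jo} one-dimensional gases with long range attraction. Lebowitz, Mazel and Presutti \cite{LMP} proved a liquid-vapor transition for a Kac attraction of finite range balanced by a four-body repulsion. More recently He, Jauslin, Lebowitz and Peled \cite{HJLP} obtained one for a Kac pair potential defined through a fixed partition of space into boxes, and Dereudre and Renaud-Chan \cite{DR} proved first order transitions for saturated interactions. The preprints \cite{OA} construct radial pair potentials in $\R^3$, with tails $o(r^{-3})$ and $O(r^{-3-1/32})$, whose free energy is singular in the temperature. None of these results covers the Morse potential or the other standard potentials of molecular physics.

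In this paper we prove that the three-dimensional Morse gas condenses, provided its parameter $\varrho$ is close enough to the value $\ln16$ below which it collapses. The potential is not modified in any way. It decays exponentially, and the ranges of its attractive and repulsive parts are in the fixed ratio two.

The mechanism is not that of van der Waals. A stable Morse potential is positive definite, so its mean field free energy is strictly convex and predicts no transition. The transition is produced by the discreteness of the particles. Up to a term linear in $n$, the lowest energy per unit volume at a large density $n$ is proportional to $\e n^2+c_*n^{2/3}$, where $\e$ measures the distance from the stability threshold. The second term is concave. It makes the vacuum compete with a phase of density of order $\e^{-3/4}$, and an interface between the two has thickness of order $\e^{-1/2}$.

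The main difficulty is that nothing is known about the dense phase. It is presumably a crystal, but we know neither its ground state nor any expansion for it. We prove instead a gluing inequality (Proposition \ref{glue}): two configurations of nearly equal density can be joined at a cost much smaller than that of an interface. This allows a Peierls argument in which the regions bounded by contours are glued into the unknown equilibrium states themselves (Proposition \ref{peierls}).

Several ingredients are borrowed. Coarse grained contours come from Pirogov-Sinai theory in the form used in \cite{LMP,Pr}, and the separate treatment of small and large contours goes back to Zahradn\'\i k \cite{Za}. Writing the energy as a local functional of a field, and cutting it along surfaces, is inspired by the work of Sandier and Serfaty on Coulomb gases \cite{SS}. We also use Modica's interface estimate \cite{Mo}, stratified sampling \cite{BC} and Shearer's inequality \cite{Sh}.

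\section{Notations and Results}

We write $|A|$ for the volume of a set $A\subset\R^3$ and $\#$ for cardinalities. A configuration $X$ is a locally finite family of points, with repetitions allowed, and $\mu_X=\sum_{x\in X}\delta_x$.

\subsection{The Morse gas in the grand canonical ensemble}

The Morse potential with parameter $\varrho>0$ is
$$V(r)=e^{2\varrho(1-r)}-2e^{\varrho(1-r)} .$$
In $\R^3$ it is stable if and only if $\varrho\ge\ln16$ (see \cite{Ru}, and (\ref{four}) below). We assume $\varrho>\ln16$ and put
$$\e=\frac{e^\varrho-16}{e^\varrho-1}.$$
The stability constant $B$ is the least number such that $\sum_{i<j}V(|x_i-x_j|)\ge-BN$ for all $N$ and all $x_1,\dots,x_N$. The partition function in a cube $\Lambda$ and the pressure are
$$\Xi_\Lambda(\beta,\lambda)=\sum_{N\ge0}\frac{\lambda^N}{N!}\int_{\Lambda^N}e^{-\beta\sum_{i<j}V(|x_i-x_j|)}dx,\qquad
\beta P(\beta,\lambda)=\lim_{|\Lambda|\to\infty}\frac{\ln\Xi_\Lambda(\beta,\lambda)}{|\Lambda|}.$$
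The limit exists and is convex in $\ln\lambda$ \cite{Ru}. Its left and right derivatives with respect to $\ln\lambda$ are the densities $n_-(\beta,\lambda)\le n_+(\beta,\lambda)$.

\begin{defi}
The gas has a first order phase transition at $(\beta,\lambda)$ if $n_-(\beta,\lambda)<n_+(\beta,\lambda)$.
\end{defi}

The Mayer series is $|\Lambda|^{-1}\ln\Xi_\Lambda=\sum_{k\ge1}C_k(\beta,\Lambda)\lambda^k$. Let ${\cal R}(\beta)$ be the convergence radius of $\sum_k\sup_\Lambda|C_k(\beta,\Lambda)|\lambda^k$, and let $\|V\|=\int_{\R^3}|V(|x|)|dx$. The known lower bound \cite{BF,MPS,PY} is
\begin{equation}\label{bf}
{\cal R}(\beta)\ge\frac1{e^{\beta B+1}\beta\|V\|}.
\end{equation}

Our result involves one numerical constant.

\begin{defi}\label{cstar}
Let $A$ be an open cube of side $s$. Let $e(s)$ be the infimum of $s^{-3}\int_A\psi^2$ over all configurations $X$ in $A$ and all $\psi\in L^2(A)$ with $\Delta\psi=4(\mu_X-1)$ in $A$. No boundary condition is imposed. We set
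$$c_*=\liminf_{s\to\infty}e(s),\qquad u_*=(c_*/3)^{3/4},\qquad n_*=(\ln16)^3u_*.$$
\end{defi}
We will see in Lemma \ref{pos} that $0<c_*<\infty$.

\subsection{Results}

\begin{teo}\label{main}
For every $\delta_0>0$ there is $\e_0>0$ with the following property. If $0<\e<\e_0$ and $\beta\ge\e^{-1/3}$, there is a fugacity $\lambda_c=\lambda_c(\varrho,\beta)$ such that
\begin{equation}\label{jump}
\e^{3/4}n_-(\beta,\lambda_c)\le\delta_0n_*,\qquad
\big|\e^{3/4}n_+(\beta,\lambda_c)-n_*\big|\le\delta_0n_*,
\end{equation}
and
\begin{equation}\label{lc}
\Big|\frac{\ln\lambda_c}\beta+\frac{V(0)}2-480\pi u_*\e^{1/4}\Big|\le\delta_0\e^{1/4}.
\end{equation}
In particular there is $\varrho_0>\ln16$ such that, for all $\varrho\in(\ln16,\varrho_0)$, the Morse gas has a first order phase transition at every sufficiently low temperature.
\end{teo}

Thus the isotherms, in the density-pressure plane, contain a horizontal segment. The theorem also bounds the Mayer radius from above.

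\begin{cor}\label{mayer}
There is a constant $C$ such that, for $\e$ small and $\beta\ge\e^{-1/3}$,
$$\frac{e^{-\beta B}}{e\beta\|V\|}\le{\cal R}(\beta)\le\lambda_c\le e^{-\beta(B-C\e^{1/4})}.$$
Moreover $B\to112$ as $\varrho\downarrow\ln16$.
\end{cor}

\rem By Corollary \ref{mayer}, the factor $e^{-\beta B}$ in (\ref{bf}) cannot be replaced by $e^{-a\beta B}$ with a fixed $a<1$, and the obstruction is an actual phase transition.

\rem The number $\varrho_0$ is not explicit. We do not reach the value $\varrho=6$ considered in \cite{MPS}, nor the 12-6 Lennard-Jones potential. We also make no claim about the structure of the dense phase.

\medskip
Section 3 rewrites the energy as a local functional and identifies two competing densities. Section 4 contains the gluing inequality and Section 5 the Peierls estimate. Theorem \ref{main} and Corollary \ref{mayer} are proved in Section 6. The appendix deals with boundary conditions.

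\section{The Morse energy as a local functional}

From now on $C$ denotes a positive absolute constant, which may change from line to line. Three parameters $\eta$, $J$, $\delta_0$ will be fixed independently of $\e$. The symbol $o(1)$ denotes a quantity which tends to zero as $\e\to0$ with these parameters fixed. It is uniform in the configurations, in $\beta\ge\e^{-1/3}$, and in the volume once the volume is large enough (depending on $\e$ and $\beta$). We always assume $\e$ small.

\subsection{The field of a configuration}

Put
$$\xi=\e^{-1/2},\qquad\alpha=\frac{2e^\varrho-8}{e^\varrho-1}\in[8/5,2),\qquad\kappa=\frac\pi2e^\varrho(e^\varrho-1).$$
We rescale lengths by $\varrho$ and define $v$ by $V(|x|)=\kappa v(\varrho x)$. The Fourier transform of $e^{-a|x|}$ is $8\pi a(a^2+k^2)^{-2}$, so
\begin{equation}\label{four}
\tfrac12\hat v(k)=(k^4+\alpha k^2+\xi^{-2})\,\hat G(k)^2,\qquad\hat G(k)=\frac4{(1+k^2)(4+k^2)}.
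\end{equation}
Here $G(x)=(e^{-|x|}-e^{-2|x|})/(3\pi|x|)$ is a positive function of integral one. It is the fundamental solution of
$$L=1-\tfrac54\Delta+\tfrac14\Delta^2 .$$

We work on a cubic torus $\Lambda$ of integer side, with $v$ and $G$ periodized. The \emph{field} of a configuration $X$ is $\varphi=G*\mu_X\ge0$. It satisfies $L\varphi=\mu_X$ and $\int\varphi=\#X$. We write $u=\xi^{-3/2}\varphi$. For a function $\Phi$ let
$$q[\Phi]=\xi^{-1}\big(|\Delta\Phi|^2+\alpha|\nabla\Phi|^2+\xi^{-2}\Phi^2\big),\qquad h_t[\Phi]=q[\Phi]-t\xi^{-3/2}\Phi .$$
By (\ref{four}), for $f\in H^{-2}(\Lambda)$, and in particular for finite measures,
$$Q(f):=\frac1{2\xi}\langle f,v*f\rangle=\int q[G*f]\le C\|f\|_{H^{-2}}^2 .$$
Let $\Pi$ be the Poisson process of unit intensity, and define
$$H_t(X)=\int h_t[\varphi]=Q(\mu_X)-t\xi^{-3/2}\#X,\qquad Z_t=\int e^{-\bb H_t}d\Pi,\qquad\PP_t=Z_t^{-1}e^{-\bb H_t}\Pi,$$
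where
\begin{equation}\label{param}
\bb=\kappa\beta\xi\ge\xi^{5/3},\qquad\ln\lambda=3\ln\varrho-\tfrac12\beta V(0)+\kappa\beta t\xi^{-1/2}.
\end{equation}
The measure $\PP_t$ is the translation invariant Gibbs measure of the rescaled gas with periodic boundary conditions. The following standard fact is proved in the appendix.

\begin{pro}\label{per}
As $|\Lambda|\to\infty$, $|\Lambda|^{-1}\ln Z_t\to\varrho^{-3}\beta P(\beta,\lambda)-1$.
\end{pro}

\subsection{A local lower bound}

\begin{lem}\label{pos}
$0<c_*<\infty$.
\end{lem}

\pf The configuration $\mathbb Z^3$ admits a periodic solution $\psi$, which is locally square integrable. So $c_*<\infty$. Fix a smooth $\zeta$ with $0\le\zeta\le1$ and $\zeta(0)=1$, supported in $\{|x|<1/4\}$. Then $0<\int\zeta<1/2$. Consider a unit cube in $A$ with center $z$. If no particle is within distance $1/4$ of $z$, test the equation with $\zeta(\cdot-z)$; the result is $-4\int\zeta$. Otherwise test it with $\zeta$ centered at such a particle; the result is at least $2$. In both cases the Schwarz inequality shows that the integral of $\psi^2$ over the unit cube is at least $1/C$. \fin

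Put $t_*=4u_*$, $u_-=0$, $u_+=u_*$ and $d(u)=\min_\pm|u-u_\pm|$. The function $u+c_*u^{-1/3}$ has positive second derivative, and its minimum $t_*$ is attained at $u_*$. Hence
\begin{equation}\label{well}
W(u):=u^2+c_*u^{2/3}-t_*u\ge d(u)^2/C\qquad(u\ge0).
\end{equation}
We denote by $\square$ a unit cube of the integer grid, and by $N_\square$ the number of particles in it.

\begin{lem}\label{low}
There is a number $\vartheta=o(1)$ such that, for every configuration and every $\square$,
\begin{equation}\label{exc}
E_\square:=\vartheta+\int_\square h_{t_*}[\varphi]\ \ge\ \frac1C\int_\square\big(\xi^2|\nabla u|^2+d(u)^2\big).
\end{equation}
Moreover
\begin{equation}\label{ctrl}
\int_\square\big(q[\varphi]+u^2\big)+\xi^{-3}N_\square^2\le C(1+E_\square).
\end{equation}
\end{lem}

\pf Divide $\square$ into cubes $A$ of side $s=1/\lceil\xi^{1/8}\rceil$. Let $n$ be the mean of $\varphi$ on $A$, and let $\psi=\Delta\varphi$. The equation $L\varphi=\mu_X$ reads
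$$\Delta\psi=4(\mu_X-n)+5\psi-4(\varphi-n).$$
Let $\psi_0\in H^1_0(A)$ solve $\Delta\psi_0=5\psi-4(\varphi-n)$. By the Poincar\'e inequalities, $\|\psi_0\|\le Cs^2(\|\psi\|+s\|\nabla\varphi\|)$, with norms in $L^2(A)$. Since $\Delta(\psi-\psi_0)=4(\mu_X-n)$, rescaling Definition \ref{cstar} gives
$$s^3n^{2/3}e(sn^{1/3})\le\|\psi-\psi_0\|^2\le(1+Cs^2)\|\psi\|^2+Cs^2\|\nabla\varphi\|^2 .$$
If $n\ge\xi^{3/4}$, then $sn^{1/3}\to\infty$ and $e(sn^{1/3})\ge c_*-o(1)$. If $n<\xi^{3/4}$, then $n^{2/3}\le\xi^{1/2}$. By concavity, $s^3n^{2/3}\ge\int_A\varphi^{2/3}$. Summing over $A$,
$$\int_\square|\Delta\varphi|^2\ge(c_*-o(1))\int_\square\varphi^{2/3}-o(1)\int_\square|\nabla\varphi|^2-o(1)\xi .$$
Therefore
$$\int_\square h_{t_*}[\varphi]\ge\int_\square\big(\xi^2|\nabla u|^2+W(u)-o(1)(1+u^{2/3})\big).$$
Now (\ref{exc}) follows from (\ref{well}) and $u^{2/3}\le C(1+d(u)^2)$. For (\ref{ctrl}), use $u\le u_*+d(u)$ and $q[\varphi]=h_{t_*}[\varphi]+t_*u$. Note also that $N_\square\le C\int_\square\varphi$, because $G$ is bounded below on $\{|x|\le2\}$. \fin

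We call \emph{excess} the non-negative function $E(x)$ which equals $E_\square$ on each $\square$.

\subsection{Lower bounds on the partition function}

Let $S$ be a union of unit cubes. Integrating out the particles in $S$ gives the function
$$H^S_t(X)=-\frac1\bb\ln\int e^{-\bb H_t((X\setminus S)\cup X')}\,\Pi_S(dX'),$$
which depends only on $X\setminus S$. At the temperatures we consider, entropy is a small correction.

\begin{lem}\label{jig}
$\displaystyle H_t^S(X)\le H_t(X)+o(1)\sum_\square e^{-\dist(\square,S)/4}\big(1+\xi^{-3}N_\square^2\big)$.
\end{lem}

\pf Restrict the integral to the configurations obtained by moving each particle of $X\cap S$ by at most $\xi^{-3}$ inside its unit cube. The function $v$ is Lipschitz, with $|\nabla v(x)|\le Ce^{-|x|/2}$. So $H_t$ changes by at most $C\xi^{-4}\sum_\square e^{-\dist(\square,S)/4}N_\square^2$. In a cube containing $N$ particles, the restriction has probability at least $e^{-1}(\xi^{-9}/C)^N/N!$. The logarithm of this is at least $-C\xi^{3/2}(1+\xi^{-3}N^2)\ln\xi$, and $\xi^{3/2}\ln\xi=o(1)\bb$ by (\ref{param}). \fin

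\begin{lem}\label{trial}
Given $\e$ and a positive integer $j$, there is a sequence of tori, with sides tending to infinity and divisible by $j$, on which
$$\ln Z_t\ge\bb|\Lambda|\big(u_*(t-t_*)_+-o(1)\big)\qquad(0\le t\le2t_*).$$
\end{lem}

\pf The empty configuration gives $\ln Z_t\ge-|\Lambda|$, which settles the case $t\le t_*$.

Let $n=u_*\xi^{3/2}$. By Definition \ref{cstar} there are cubes $A$ of side $s\to\infty$, configurations $Y$ and functions $\psi$ with $\Delta\psi=4(\mu_Y-n)$ in $A$ and $s^{-3}\int_A\psi^2\to c_*n^{2/3}$. Place $A$ in the smallest torus whose side is a multiple of $j$ and at least $s$. In this proof $O(\cdot)$ refers to $s\to\infty$ at fixed $\e$.

Among the concentric cubes $A'$ of side between $s-\sqrt s$ and $s-20$, choose one for which the integral of $\psi^2$ within distance $5$ of $\partial A'$ is $O(s^{5/2})$. Let $X=Y\cap A'$. Let $\theta$ be a smooth cutoff with bounded derivatives, supported in $A'$ and equal to one at distance at least $1$ from $\partial A'$. Then
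$$\mu_X=n+\tfrac14\Delta(\theta\psi)+f,\qquad f=(1_{A'}-\theta)\mu_Y-(1-\theta)n+\tfrac14\big(\theta\Delta\psi-\Delta(\theta\psi)\big).$$
Testing the equation for $\psi$ with a bump function bounds $N_\square$ by $Cn$ plus $C$ times the $L^2$ norm of $\psi$ near $\square$. Hence $\|f\|^2_{H^{-2}}=O(s^{5/2})$. So $Q(f)=O(s^{5/2})$ and $\#X/|\Lambda|\to n$.

The constant $n$ is $Q$-orthogonal to $\Delta(\theta\psi)$, and $k^4(k^4+\alpha k^2+\xi^{-2})\hat G^2\le16$. Therefore
$$Q\big(n+\tfrac14\Delta(\theta\psi)\big)\le u_*^2|\Lambda|+\xi^{-1}\int_A\psi^2 .$$
It follows that $\limsup Q(\mu_X)/|\Lambda|\le u_*^2+c_*u_*^{2/3}=t_*u_*$. Finally apply Lemma \ref{jig} with $S=\Lambda$, noting that $\xi^{-3}\sum N_\square^2\le C\int u^2\le CQ(\mu_X)$. \fin

We use only these tori, with $j$ the side of the blocks introduced in Section 4. Let $m(t)=\E_tu(x)/u_*$ be the normalized density. It is continuous and strictly increasing in $t$. Write $\bar E(t)=\E_tE(x)$.

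Since relative entropy is non-negative, $\bb\,\E_tH_t\le-\ln Z_t$. By Lemma \ref{trial} this gives
\begin{equation}\label{apriori}
\bar E(t)+u_*(t_*-t)_+\,m(t)+u_*(t-t_*)_+\,(1-m(t))\le o(1)\qquad(0\le t\le2t_*).
\end{equation}
Fix $\delta_0\in(0,1/2)$. By (\ref{apriori}) there are $t_-<t_+$, depending on $\Lambda$, such that
\begin{equation}\label{tpm}
m(t_-)=\delta_0,\qquad m(t_+)=1-\delta_0,\qquad t_\pm=t_*+o(1),\qquad\bar E(t_\pm)=o(1).
\end{equation}
Our goal is to show that, for fixed small $\e$, the difference $t_+-t_-$ tends to zero as $|\Lambda|\to\infty$.

\section{A gluing inequality}

\subsection{Tiles, cells and blocks}

Let $J\ge2$ be an integer, $\delta=1/J$ and $K=J^4$. Let $\ell$ be the least multiple of $J$ with $\ell\ge\xi$. We partition $\Lambda$ into \emph{blocks} of side $K\ell$, blocks into \emph{cells} of side $\ell$, and cells into \emph{tiles} of side $\delta\ell$. The distance $|b-b'|$ between blocks is measured in block units and in the maximum norm. Blocks at distance one are \emph{adjacent}, and connectedness refers to this relation. If $D$ is a union of blocks, $\#D$ is their number.

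For a union $A$ of cells let
$$E(A)=\ell^{-3}\int_AE,\qquad M^\pm(A)=\ell^{-3}\int_A(u-u_\pm)^2 .$$
Clearly
\begin{equation}\label{Mpm}
M^+(A)+M^-(A)\ge\tfrac12u_*^2\ell^{-3}|A|,\qquad M^\pm(A)\le C\big(\ell^{-3}|A|+E(A)\big).
\end{equation}

\begin{lem}\label{iso}
If $A$ is a cube made of cells, then $\min_\pm M^\pm(A)\le C\big(E(A)+E(A)^{3/2}\big)$.
\end{lem}

\pf Take $\ell$ as the unit of length. By (\ref{exc}), $\int_Ad(u)|\nabla u|\le CE(A)$. By the coarea formula, for some $z\in(u_*/3,2u_*/3)$ the set $\{u>z\}$ has perimeter at most $CE(A)$ inside $A$. By the relative isoperimetric inequality in a cube, this set or its complement has volume at most $CE(A)^{3/2}$. On the other one, $|u-u_\sigma|\le2d(u)$ for a fixed sign $\sigma$. Everywhere $|u-u_\sigma|\le u_*+d(u)$. \fin

\subsection{The inequality}

For a union $D$ of blocks, let $S(D)$ be the union of the blocks at distance at most $2$ from both $D$ and its complement. Define the weight
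$$w_D=K^{-3}\sum_y1_{D+y},\qquad y\in\{0,\ell,\dots,(K-1)\ell\}^3 .$$
It is constant on cells, additive in $D$, and has integral $|D|$. On a block $b$ it equals $1$ if $b$ and its neighbors are in $D$. For $\sigma=\pm$ define the cost
$${\cal C}_b^\sigma(X)=\delta K^2+\frac{M^\sigma(b)}K+\delta\sum_{b'}e^{-|b-b'|}E(b').$$

\begin{pro}\label{glue}
Let $0\le t\le2t_*$ and $\sigma=\pm$. Let $D$ be a union of blocks and $S=S(D)$. Let $X_1,X_2$ be configurations with fields $\varphi_1,\varphi_2$, and let $X=(X_1\cap D)\cup(X_2\setminus D)$. If $\e$ is small, depending on $J$, then
$$H_t^S(X)\le\int w_Dh_t[\varphi_1]+\int(1-w_D)h_t[\varphi_2]+C\ell^3\sum_{b\subset S}\big({\cal C}^\sigma_b(X_1)+{\cal C}^\sigma_b(X_2)\big).$$
\end{pro}

\pf An index $i=1,2$ refers to the configuration $X_i$. Fix a shift $y$, let $\Sigma=\partial(D+y)$, and let $\cal N$ be the set of cells within distance $3\ell$ of $\Sigma$ in the maximum norm. These cells lie in $S$. Put
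$${\cal K}_y=\ell^3\sum_i\sum_{c\in\cal N}\big(\delta+\delta^{-3}E_i(c)+M_i^\sigma(c)\big),\qquad
{\cal T}=\ell^3\sum_i\sum_{b\subset S}\Big(K^3+\sum_{b'}e^{-|b-b'|}E_i(b')\Big).$$
Call a quantity \emph{negligible} if it is at most $C{\cal K}_y+o(1){\cal T}$. We will show that
\begin{equation}\label{goal}
H_t^S(X)\le\int_{D+y}h_t[\varphi_1]+\int_{\Lambda\setminus(D+y)}h_t[\varphi_2]+\text{negligible}.
\end{equation}
The set $\partial D$ lies in the planes of the block grid, so a given cell belongs to $\cal N$ for a fraction at most $C/K$ of the shifts. Since $\delta^{-3}/K=\delta$, averaging (\ref{goal}) over $y$ proves the proposition.

\medskip\noindent{\it 1. Interpolation of the fields.}
Call a cell $c$ \emph{rough} if it touches $\Sigma$ and $M_i^\sigma(c)>\delta^3$ for some $i$. For this $i$ we have
\begin{equation}\label{rough}
1\le C\big(\delta^{-3}E_i(c)+M_i^\sigma(c)\big).
\end{equation}
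Indeed this is trivial if $E_i(c)>1$. Otherwise Lemma \ref{iso} gives either $M_i^\sigma(c)\le CE_i(c)$ or $M_i^{-\sigma}(c)\le CE_i(c)$, and in the second case we use (\ref{Mpm}).

Let $R$ be the union of the tiles touching $\Sigma$ and of the cells which are rough or touch a rough cell. By (\ref{rough}), $|R|\le C{\cal K}_y$. Let $\omega(x)=e^{-\dist(x,R)/2}$. Then $\int\omega\le C|R|$, and outside $\cal N$ the distance to $R$ is at least $\ell$. Hence
\begin{equation}\label{neg}
\int\omega\,(1+E_1+E_2)\quad\text{is negligible.}
\end{equation}

By mollifying indicator functions, choose smooth cutoffs with values in $[0,1]$ as follows.
\begin{itemize}
\item[-] $\zeta'$ vanishes on the rough cells, equals $1$ outside the cells touching them, and satisfies $|\nabla\zeta'|^2+|\Delta\zeta'|\le C\ell^{-2}$.
\item[-] $\zeta_1''$ vanishes outside $D+y$, equals $1$ on the tiles of $D+y$ not touching $\Sigma$, and satisfies $|\nabla\zeta_1''|^2+|\Delta\zeta_1''|\le C(\delta\ell)^{-2}$.
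\item[-] $\zeta''_2$ is defined in the same way for the complement of $D+y$.
\end{itemize}
Put
$$\Phi=\xi^{3/2}\Big(u_\sigma+\sum_i\zeta'\zeta''_i\,(u_i-u_\sigma)\Big)\ge0 .$$
Outside $R$, $\Phi$ equals $\varphi_1$ in $D+y$ and $\varphi_2$ in its complement. Let $T$ be the union of the cells which touch $\Sigma$ and are not rough. By the Leibniz rule,
$$q[\Phi]\le C\big(1+q[\varphi_1]+q[\varphi_2]\big)+C\delta^{-2}\,1_T\sum_i(u_i-u_\sigma)^2 .$$
The last term has integral at most $C\delta\ell^3$ on each cell of $T$. So (\ref{ctrl}) and (\ref{neg}) show that
\begin{equation}\label{I}
{\cal I}:=\int\omega\,(1+q[\Phi])\quad\text{is negligible.}
\end{equation}
Since $h_t[\Phi]\le q[\Phi]$ and $h_t[\varphi_i]\ge-tu_i$ on $R$, we also get
\begin{equation}\label{step1}
\int h_t[\Phi]\le\int_{D+y}h_t[\varphi_1]+\int_{\Lambda\setminus(D+y)}h_t[\varphi_2]+\text{negligible}.
\end{equation}

\medskip\noindent{\it 2. A positive measure whose field is close to $\Phi$.}
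Let $R'$ be the set of points within distance $1$ of $R$. Choose smooth $\theta_1,\theta_2$ with values in $[0,1]$ and derivatives up to second order bounded by $C$. We require that $\theta_1$ be supported in the interior of $(D+y)\setminus R$ and equal $1$ on $(D+y)\setminus R'$, and similarly for $\theta_2$ and the complement of $D+y$. Let $\theta_0=1-\theta_1-\theta_2$ and
$$\nu=\theta_1\mu_{X_1}+\theta_2\mu_{X_2}+\theta_0\Phi .$$
Near the support of $\theta_i$ we have $\mu_{X_i}=L\Phi$. Therefore
$$\nu-L\Phi=-\tfrac14\theta_0(\Delta-5)\Delta\Phi=\Delta f_2+\operatorname{div}f_1+f_0,\qquad|f_j|\le C\,1_{R'}|\Delta\Phi| .$$
Let $\Psi=G*\nu-\Phi$. The functions $\Psi$, $\nabla\Psi$, $\Delta\Psi$ are sums of convolutions of the $f_j$ with $G$, $\nabla G$, $\nabla^2G$, $\nabla\Delta G$ and $\Delta^2G$. These kernels are finite measures against which $e^{|x|/2}$ is integrable; the last one is $5\Delta G-4G$ plus a point mass. Since the $f_j$ are supported in $R'$, Young's inequality gives
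$$\int\omega^{-1}q[\Psi]\le C\xi^{-1}\int_{R'}|\Delta\Phi|^2\le C{\cal I}.$$
Now use $q[\Phi+\Psi]\le(1+\omega)q[\Phi]+(1+\omega^{-1})q[\Psi]$ and $\nu(\Lambda)=\int\Phi+\int f_0$. We obtain
\begin{equation}\label{step2}
Q(\nu)-t\xi^{-3/2}\nu(\Lambda)\le\int h_t[\Phi]+C{\cal I}.
\end{equation}

\medskip\noindent{\it 3. From the measure to particles.}
We construct a random configuration $X'$ with $\E\mu_{X'}=\nu$, making all choices independently. Keep each particle $x\in X_i$ with probability $\theta_i(x)$.

Next consider a unit cube on which $\theta_0\Phi$ has mass $M>0$. Divide it into $j^3$ equal subcubes, $j=\lceil M^{1/3}\rceil$, and order them so that consecutive ones touch. Following this order, cut the measure $\theta_0\Phi$ into consecutive portions of mass one and a remainder of mass less than one. A portion meeting $r$ subcubes has diameter at most $2r/j$, and the numbers $r$ add up to at most $j^3+M+1$. So the diameters add up to at most $C(1+M^{2/3})$. Place one particle according to each portion of mass one. With probability equal to the mass of the remainder, place one more according to the normalized remainder.

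We have $\E H_t(X')=Q(\nu)-t\xi^{-3/2}\nu(\Lambda)+\E Q(\mu_{X'}-\nu)$, and the last term is the sum of the variances of the individual choices. Because $v$ is Lipschitz, a portion of mass one contributes at most $C/\xi$ times its diameter. The remainder contributes at most $C/\xi$. The total for the unit cube is at most
$$C\xi^{-1}(1+M^{2/3})\le C\int_\square(1+q[\Phi]),$$
and the sum over unit cubes is at most $C{\cal I}$.

A particle of $X_i$ contributes at most $C/\xi$, and only if it is within distance $1$ of $\partial R$. In a cell $c\in\cal N$, the unit cubes containing such points form a set $F$ of volume at most $C\ell^2$. By (\ref{exc}) and the Schwarz inequality, these particles contribute at most
$$C\xi^{1/2}\int_Fu_i\le C\xi^{1/2}\Big(\ell^2+\ell\,\big(\ell^3E_i(c)\big)^{1/2}\Big)\le C\ell^3\big(\delta+\delta^{-1}E_i(c)\big).$$
Thus $\E Q(\mu_{X'}-\nu)$ is negligible.

\medskip\noindent{\it 4. Conclusion.}
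By (\ref{I}), (\ref{step1}), (\ref{step2}) and step 3, some realization $X'$ has $H_t(X')$ bounded by the right side of (\ref{goal}). It agrees with $X$ outside $S$, so $H_t^S(X)=H_t^S(X')$. By construction and (\ref{ctrl}), it satisfies $\xi^{-3}N_\square(X')^2\le C(1+E_1+E_2)$ on each $\square$. The error in Lemma \ref{jig} is therefore $o(1){\cal T}$, and (\ref{goal}) follows. \fin

\section{A Peierls estimate}

\subsection{Contours}

Let $\eta>0$ be small.

\begin{defi}
A block $b'$ is a seed if $E(b')>\eta K^2$. A block $b$ is bad if $|b-b'|\le2\,(E(b')/\eta K^2)^{1/3}$ for some seed $b'$, and good otherwise. A contour is a connected component of the set of bad blocks.
\end{defi}

A seed $b'$ makes at most $125E(b')/(\eta K^2)$ blocks bad, all in its own contour. So for any union $\Gamma$ of contours
\begin{equation}\label{cost}
\sum_{b'\subset\Gamma,\ b'\text{ seed}}E(b')\ge\frac{\eta K^2}{125}\,\#\Gamma .
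\end{equation}

Let $b$ be good, and let $b^*$ be the cube of the blocks within distance $2$ of $b$. Then $E(b')\le\eta K^2\max(1,|b-b'|^3)$ for all $b'$, and $E(b^*)\le125\eta K^2$. By Lemma \ref{iso} there is a sign $\sigma$ with
\begin{equation}\label{label}
M^\sigma(b^*)\le C\big(E(b^*)+E(b^*)^{3/2}\big)\le C(\eta K^2+\eta^{3/2}K^3).
\end{equation}
For small $\eta$, (\ref{Mpm}) shows that this sign is unique and is the same for adjacent good blocks. We call it the \emph{label} of $b$. The preceding bounds give
\begin{equation}\label{cgood}
{\cal C}^\sigma_{b'}\le C(\delta+\eta^{3/2})K^2\quad\text{if $b'$ is within distance 2 of a good block with label $\sigma$.}
\end{equation}
What matters is that $\eta^{3/2}$ is much smaller than the $\eta$ in (\ref{cost}).

Let $a_b$ be the mean of $u/u_*$ on $b$. Let $\chi_b=1$ if $b$ is good with label $+$, and $\chi_b=0$ otherwise.

\begin{lem}\label{pure}
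For $\sigma=\pm$ we have $\E_{t_\sigma}|a_b-\chi_b|=o(1)$ and $\E_{t_\sigma}{\cal C}_b^\sigma\le C(\delta+\delta_0)K^2$.
\end{lem}

\pf By (\ref{tpm}), $\E E(b)=o(1)$. By (\ref{cost}) and translation invariance, $b$ is bad with probability $o(1)$. On the event that $b$ is good with label $\sigma'$, (\ref{label}) gives $M^{\sigma'}(b)\le CKE(b^*)$, and $|a_b-\chi_b|^2\le CK^{-3}M^{\sigma'}(b)$. In all cases $a_b\le1+CE(b)^{1/2}$. This proves the first claim.

Together with (\ref{tpm}), it shows that under $\PP_{t_\sigma}$ the block $b$ is good with label $\sigma$ with probability $1-\delta_0-o(1)$. By (\ref{Mpm}), $\E M^\sigma(b)\le C\delta_0K^3+o(1)$. The second claim follows. \fin

\subsection{The estimate}

For a law $\PP$ on configurations and a union $I$ of blocks, let ${\cal S}_I(\PP)\ge0$ be the relative entropy of its restriction to $I$ with respect to $\Pi_I$. We use three standard facts.
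\begin{itemize}
\item[-] Gibbs variational principle: $\ln\int e^Fd\Pi_I\ge\E F-{\cal S}_I(\PP)$, with equality when the restriction of $\PP$ to $I$ is proportional to $e^F\Pi_I$.
\item[-] Superadditivity: ${\cal S}_I+{\cal S}_{I'}\le{\cal S}_\Lambda$ if $I$ and $I'$ are disjoint.
\item[-] Shearer's inequality: $\sum_j{\cal S}_{I_j}\le k\,{\cal S}_\Lambda$ if every block lies in exactly $k$ of the sets $I_j$. Applied to the translates of $I$, it gives ${\cal S}_I(\PP)\le(\#I/\#\Lambda)\,{\cal S}_\Lambda(\PP)$ for translation invariant $\PP$.
\end{itemize}

\begin{defi}
A decomposition is a partition ${\cal D}=(\Gamma,D^+,D^-)$ of the blocks such that no block of $D^+$ is adjacent to a block of $D^-$. A configuration is compatible with $\cal D$ if $\Gamma$ is a union of its contours and every block of $D^\pm$ adjacent to $\Gamma$ has label $\pm$.
\end{defi}

Let $1_{\cal D}$ be the indicator of compatibility. Put $p(t)=\ln Z_t/\#\Lambda$ and
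$$\tau=\bb\,\ell^3K^2\eta/1000 .$$
Note that $1/\tau=o(1)$.

\begin{pro}\label{peierls}
One can fix $\eta$ and $J$ so that the following holds for every sufficiently small $\delta_0$, once $\e$ is small enough. Let $\cal D$ be a decomposition, let $t\in\{t_-,t_+\}$, and let $\tilde h=w_{D^+}h_{t_+}+w_{D^-}h_{t_-}+w_\Gamma h_t$. Then
$$\ln\int1_{\cal D}\,e^{-\bb\int\tilde h[\varphi]}\,d\Pi\le p(t_+)\#D^++p(t_-)\#D^-+(p(t)-\tau)\#\Gamma .$$
\end{pro}

\pf We may assume that the integral is positive. Let $\PP'$ be the law proportional to the integrand times $\Pi$. The left side equals $-\bb\,\E'\!\int\tilde h-{\cal S}_\Lambda(\PP')$.

Fix $\sigma=\pm$ and write $D=D^\sigma$, $S=S(D)$, $I^\sigma=D\setminus S$ and $I'=\Lambda\setminus(D\cup S)$. Let $X_1$ have law $\PP'$, let $X_2$ be independent with law $\PP_{t_\sigma}$, and form $X$ as in Proposition \ref{glue}. We have $Z_{t_\sigma}=\int e^{-\bb H^S_{t_\sigma}}d\Pi_{\Lambda\setminus S}$, so the variational principle gives
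\begin{equation}\label{var}
p(t_\sigma)\#\Lambda\ge-\bb\,\E H^S_{t_\sigma}(X)-{\cal S}_{I^\sigma}(\PP')-{\cal S}_{I'}(\PP_{t_\sigma}).
\end{equation}
Every block of $S$ is within distance $2$ of a block of $D$ adjacent to $\Gamma$, which is good with label $\sigma$ for $X_1$. In particular $\#S\le C\#\Gamma$. By (\ref{cgood}) and Lemma \ref{pure}, the expectation of the last term in Proposition \ref{glue} is at most $C\ell^3K^2(\delta+\delta_0+\eta^{3/2})\#\Gamma$.

The energy of $X_2$ is handled by translation invariance, and its entropy by Shearer's inequality:
\begin{align*}
-\bb\,\E\!\int(1-w_D)h_{t_\sigma}[\varphi_2]-{\cal S}_{I'}(\PP_{t_\sigma})
&\ge\Big(1-\frac{\#D}{\#\Lambda}\Big)\big(-\bb\,\E_{t_\sigma}H_{t_\sigma}-{\cal S}_\Lambda(\PP_{t_\sigma})\big)\\
&=p(t_\sigma)(\#\Lambda-\#D).
\end{align*}
Inserting Proposition \ref{glue} into (\ref{var}), we find
\begin{equation}\label{side}
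-\bb\,\E'\!\int w_{D^\sigma}h_{t_\sigma}-{\cal S}_{I^\sigma}(\PP')\le p(t_\sigma)\#D^\sigma+C\bb\ell^3K^2(\delta+\delta_0+\eta^{3/2})\#\Gamma .
\end{equation}

It remains to consider $\Gamma$. The weight $w_\Gamma$ equals $1$ on the seeds in $\Gamma$, and $t=t_*+o(1)$. So (\ref{exc}), (\ref{ctrl}) and (\ref{cost}) give, for compatible configurations,
\begin{equation}\label{gain}
\int w_\Gamma h_t\ge\int w_\Gamma\big(\tfrac12E-o(1)\big)\ge\ell^3K^2\big(\eta/250-o(1)\big)\#\Gamma .
\end{equation}
Choose $\eta$, then $J$ and $\delta_0$, so that $2C(\delta+\delta_0+\eta^{3/2})\le\eta/500$, with $C$ as in (\ref{side}). Combine (\ref{side}) for both signs with (\ref{gain}), and use superadditivity. Finally $p(t)\ge-K^3\ell^3=-o(1)\tau$, so the term $p(t)\#\Gamma$ can be inserted at no significant cost. \fin

\section{Proof of Theorem \ref{main} and Corollary \ref{mayer}}

\subsection{Erasing small contours}

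The \emph{size} of a contour is the side, counted in blocks, of the smallest cube containing it. A contour of size at least $r$ has at least $r$ blocks. Let $\Gamma_r$ be the union of the contours of size at least $r$. We always take $r$ much smaller than the side of the torus. A contour $\gamma$ of size less than $r$ can then be regarded as a subset of $\R^3$. Its \emph{hull} $\hat\gamma$ is the union of $\gamma$ and the bounded components of its complement.

\begin{lem}\label{erase}
Each configuration is compatible with a decomposition $(\Gamma_r,D^+_r,D^-_r)$ in which every block outside $\Gamma_r$ and outside the hulls of the smaller contours belongs to $D_r^\sigma$, where $\sigma$ is its label.
\end{lem}

\pf Regarded as unions of closed cubes, a hull $\hat\gamma$ and the remaining blocks form two closed connected sets covering $\R^3$. Their intersection is connected, because $\R^3$ is unicoherent. Hence the blocks outside $\hat\gamma$ and adjacent to it form a connected set. They are adjacent to $\gamma$, so they are good and have a common label.

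Hulls are nested or disjoint. Give all the blocks of a maximal hull this common label, and let the other blocks outside $\Gamma_r$ keep their own. This defines $D_r^\pm$.

A block outside a maximal hull $\hat\gamma$ and adjacent to it lies in no other hull, since that hull would contain $\hat\gamma$. So $D_r^+$ and $D_r^-$ are not adjacent. A block adjacent to $\Gamma_r$ lies in no hull, since that hull would contain a contour of size at least $r$. So the configuration is compatible. \fin

\subsection{Proof of Theorem \ref{main}}

Fix $\eta$, $J$ and a small $\delta_0$ as in Proposition \ref{peierls}. We claim that, if $\e$ is small and $\beta\ge\e^{-1/3}$, then
\begin{equation}\label{claim}
t_+-t_-\to0\qquad\text{as }|\Lambda|\to\infty .
\end{equation}
Suppose not, and pass to a subsequence of tori on which $t_+-t_-$ is bounded away from zero. Put
$$g=\bb K^3\ell^3u_*(t_+-t_-),\qquad\bar m=\frac{p(t_+)-p(t_-)}g,\qquad{\cal M}(D)=\frac1{K^3\ell^3u_*}\int w_Du .$$
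The number $\bar m$ is the average of $m$ on $[t_-,t_+]$, so $0<\bar m<1$. By (\ref{tpm}), $g/\tau=o(1)$. We distinguish two cases and define
\begin{align*}
t&=t_-,&T&={\cal M}(D^+)-\bar m\,\#D^+&&\text{if }\bar m\le1/2,\\
t&=t_+,&T&=\bar m\,\#D^--{\cal M}(D^-)&&\text{if }\bar m>1/2 .
\end{align*}
Dividing the integral in Proposition \ref{peierls} by $Z_t$, we get in both cases
\begin{equation}\label{tilt}
\E_t\big[1_{\cal D}\,e^{gT}\big]\le e^{-\tau\#\Gamma}.
\end{equation}

Let $T_r$ be the value of $T$ for the decomposition of Lemma \ref{erase}. Given $\Gamma$, there are at most $2^{1+26\#\Gamma}$ decompositions. There are at most $C^k$ connected sets of $k$ blocks containing a given block. So summing (\ref{tilt}) over the possible decompositions gives
$$\E_t\exp\big(gT_r+\tfrac12\tau\#\Gamma_r\big)\le2\exp\big(e^{-\tau r/4}\,\#\Lambda\big).$$
By Jensen's inequality,
\begin{equation}\label{jensen}
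g\,\E_tT_r+\tfrac12\tau\,\E_t\#\Gamma_r\le e^{-\tau r/4}\,\#\Lambda+1 .
\end{equation}
We use this for all $r\le r_0:=\lceil(\tau/g)^{1/4}\rceil$. The number $r_0$ stays bounded along our subsequence, so it is eventually much smaller than the side of the torus.

First, $\E_tT_r\ge-\#\Lambda$, because $\bar m<1$ and $m(t)<1$. Hence
$$\frac{\E_t\#\Gamma_r}{\#\Lambda}\le\frac2\tau\Big(g+e^{-\tau r/4}+\frac1{\#\Lambda}\Big).$$
Let $F$ be the union of $\Gamma_{r_0}$, the blocks adjacent to it, and the hulls of the contours of size less than $r_0$. There are at most $\#\Gamma_r/r$ contours of size $r$, and each has a hull of at most $r^3$ blocks. Therefore, in large volume,
$$\frac{\E_t\#F}{\#\Lambda}\le C\sum_{r\le r_0}\frac{r^2}\tau\Big(g+e^{-\tau r/4}+\frac1{\#\Lambda}\Big)\le C\Big(\frac g\tau\Big)^{1/4}+\frac C\tau=o(1).$$

Write $D^\pm=D^\pm_{r_0}$. On a block $b$ outside $F$ we have $w_{D^+}=\chi_b=1$ and $w_{D^-}=0$ if $b\subset D^+$, and $w_{D^+}=\chi_b=0$ and $w_{D^-}=1$ if $b\subset D^-$. By Lemma \ref{pure}, up to errors $o(1)\#\Lambda$,
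$$\E_t{\cal M}(D^+)=\E_t\#D^+=m(t)\#\Lambda,\qquad\E_t{\cal M}(D^-)=0,\qquad\E_t\#D^-=(1-m(t))\#\Lambda .$$
By (\ref{tpm}), $\E_tT_{r_0}/\#\Lambda$ equals $(1-\bar m)\delta_0+o(1)$ in the first case and $\bar m\delta_0+o(1)$ in the second. In both cases
\begin{equation}\label{big}
\E_tT_{r_0}\ge(\delta_0/2-o(1))\,\#\Lambda .
\end{equation}
On the other hand, $e^{-\tau r_0/4}\le e^{-r_0}\le24r_0^{-4}\le24g/\tau$. So (\ref{jensen}) gives
$$\E_tT_{r_0}\le\frac{24}\tau\,\#\Lambda+\frac1g=o(1)\#\Lambda .$$
This contradicts (\ref{big}) for small $\e$, and (\ref{claim}) is proved.

Along a subsequence, $t_-$ and $t_+$ now have a common limit $t_c=t_*+o(1)$. Let $\lambda_c$ correspond to $t_c$ through (\ref{param}). Since $\kappa\to120\pi$, $t_*=4u_*$ and $1/\beta\le\e^{1/3}$, we obtain (\ref{lc}).

In the original units, the density on the torus is $\varrho^3u_*\e^{-3/4}m(t)$. For $t<t_c$ we eventually have $m(t)\le\delta_0$, and for $t>t_c$ we eventually have $m(t)\ge1-\delta_0$. Moreover $m(t)\le1+C\bar E(t)^{1/2}$ by (\ref{exc}). Together with (\ref{apriori}), this gives $m(t)\le1+o(1)$ when $t=t_*+o(1)$. The functions $|\Lambda|^{-1}\ln Z_t$ are convex and converge by Proposition \ref{per}, so these bounds pass to the one-sided derivatives of the limit. Since $\varrho\to\ln16$ and $\delta_0$ can be taken arbitrarily small, (\ref{jump}) follows. \fin

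\subsection{Proof of Corollary \ref{mayer}}

The first inequality is (\ref{bf}). The pressure is analytic for $0<\lambda<{\cal R}(\beta)$, so ${\cal R}(\beta)\le\lambda_c$. Since $Q\ge0$, we have $B\le V(0)/2$, and (\ref{lc}) gives the last inequality. Letting $\beta\to\infty$ in ${\cal R}(\beta)\le\lambda_c$ and using (\ref{bf}) and (\ref{lc}), we also get $B\ge V(0)/2-C\e^{1/4}$. Finally $V(0)\to224$ as $\varrho\downarrow\ln16$. \fin

\appendix
\section*{Appendix: proof of Proposition \ref{per}}

Here constants may depend on all parameters except the side $s$ of $\Lambda$. Regard $\Lambda$ as a cube in $\R^3$, and define $Q^0$, $H_t^0$, $Z^0_t$ with the non-periodized $v$. By (\ref{param}) and a change of variables, $e^{|\Lambda|}Z_t^0$ is the partition function $\Xi$ in a cube of side $s/\varrho$. So $|\Lambda|^{-1}\ln Z_t^0$ has the stated limit.

Both $Q(\mu_X)$ and $Q^0(\mu_X)$ are bounded below by a constant times $\sum_\square N_\square^2$. Under the corresponding Gibbs measures, the means of $H_t$ and $H^0_t$ are at most $|\Lambda|/\bb$. Hence $\sum_\square N_\square^2$ has mean $O(s^3)$ under both. The exponential decay of $v$ gives
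$$|H_t-H^0_t|\le{\rm const}\sum_\square e^{-\dist(\square,\partial\Lambda)/4}N_\square^2 .$$
Under $\PP_t$, the mean of the right side is $O(s^2)$ by translation invariance. Jensen's inequality then gives $\ln Z_t^0\ge\ln Z_t-O(s^2)$.

Conversely, restrict the integral defining $Z_t$ to configurations in the concentric cube of side $s-2\lceil\sqrt s\,\rceil$. Under the free Gibbs measure of that cube, the mean of the right side is $O(s^3e^{-\sqrt s/4})$. By Jensen's inequality, $\ln Z_t$ is at least the logarithm of the free partition function $Z_t^0$ of the smaller cube, minus $O(s^{5/2})$. \fin

\end{document}
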